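\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\newtheorem{exm}[thm]{Example}
\newtheorem*{rem-plain}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bK}{\mathbb K}
\newcommand{\bV}{\mathbb V}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sI}{\mathscr I}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\db}{\bar\partial}
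\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gr}{Gr}

\title{Algebraic approximation of K\"ahler manifolds over threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the compact K\"ahler threefolds $Z$ such that every compact K\"ahler manifold, of any dimension, which is Moishezon over $Z$ has arbitrarily small projective deformations. All threefolds have this property, except for an explicit countable list of torus quotients of Kodaira dimension zero. The same list decides whether a threefold can be approximated together with an arbitrary vector bundle.

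It follows that the projective fibres are dense in the semiuniversal deformation of every uniruled K\"ahler fourfold, and of every K\"ahler manifold whose rational quotient has dimension at most two. No bimeromorphic modification is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kodaira problem asks which compact K\"ahler manifolds have an \emph{algebraic approximation}, that is, a deformation with projective fibres arbitrarily close to the central one. Graf~\cite{Gra18} showed that a threefold of Kodaira dimension zero has a minimal model in whose semiuniversal deformation the projective fibres are dense. This has since been extended to all threefolds by Lin~\cite{Lin17}, and to minimal models of any dimension by Bakker--Guenancia--Lehn~\cite{BGL22} (for $\kappa = 0$) and Hacon--Wang~\cite{HW26}.

Uniruled manifolds are outside the scope of the results on minimal models, and some of them have no approximable bimeromorphic model~\cite{Voi06}. Yet a uniruled manifold is algebraic relative to its rational quotient. Let us say that $X$ is \emph{Moishezon over $Z$} if it is bimeromorphic to an irreducible subspace of $\P(\sE)$ which dominates $Z$, for some coherent sheaf $\sE$ on $Z$. This includes modifications and generically finite covers of $Z$, and all fibrations over $Z$ with rationally connected general fibre.

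\begin{ques}[Kodaira problem over a base] \label{ques}
For which $Z$ does every compact K\"ahler manifold that is Moishezon over $Z$ have an algebraic approximation?
\end{ques}

\subsection{Main results}

We answer Question~\ref{ques} completely for $\dim Z \le 3$. The answer is negative exactly for the following threefolds, all of which have Kodaira dimension zero.

\begin{dfn}[Exceptional threefolds] \label{dfn:exc}
A compact K\"ahler threefold is \emph{exceptional} if it is bimeromorphic to $T/G$, where $T$ is a simple non-algebraic torus of Picard number three and $G$ is a finite group of automorphisms of $T$ whose linear parts are not all $\pm 1$.
\end{dfn}

Exceptional threefolds exist, and they form countably many bimeromorphic classes (Section~\ref{sec:tori}).

\begin{thm} \label{thm:main}
Let $Z$ be a compact K\"ahler manifold of dimension at most three. The following are equivalent.
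\begin{enumerate}
\item\label{main1} Every compact K\"ahler manifold which is Moishezon over $Z$ has an algebraic approximation.
\item\label{main2} Every holomorphic vector bundle on $Z$ extends to some algebraic approximation of $Z$.
\item\label{main3} $Z$ is not an exceptional threefold.
\end{enumerate}
\end{thm}

Over the exceptional threefolds, we find the exact dimension in which approximation starts to fail.

\begin{thm} \label{thm:exc}
Let $Z$ be an exceptional threefold. Every compact K\"ahler manifold of dimension at most four which is Moishezon over $Z$ has an algebraic approximation. There is a compact K\"ahler fivefold, smooth and projective over $Z$, which has none.
\end{thm}

\begin{rem-plain}[Four-dimensional bases]
In dimension four the situation is different: already a blowup of a torus may have no algebraic approximation~\cite{Voi04}.
\end{rem-plain}

\begin{rem-plain}[Singularities]
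The positive statements extend to compact K\"ahler spaces with rational singularities. Indeed, an approximation of a resolution blows down, as in~\cite{Gra18}, by~\cite[Prop.~11.4]{KM92} and~\cite[Thm.~1.6]{Nam02}.
\end{rem-plain}

\subsection{Corollaries: uniruled manifolds}

By the \emph{rational quotient} of $X$ we mean a K\"ahler model of the base of its maximal rationally connected fibration.

\begin{cor}[Density of projective fibres] \label{cor:dense}
Let $X$ be a compact K\"ahler manifold whose rational quotient $Z$ has dimension at most three. If $Z$ is not exceptional, then $X$ has an algebraic approximation. The projective fibres are dense in $\Def(X)$ in each of the following cases:
\begin{enumerate}
\item $\dim X \le 4$;
\item $\dim Z \le 2$;
\item $h^{2,0}(X) \ne 2$.
\end{enumerate}
In particular, they are dense for every uniruled compact K\"ahler fourfold.
\end{cor}

\subsection{Outline of proof of Theorem~\ref{thm:main}}

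Given $X \subset \P(\sE)$, we have to deform $Z$ in such a way that $\sE$ and the equations of $X$ follow, including over the locus where they degenerate. There are two methods.

If $Z$ has no proper subvarieties of positive dimension, then $X$ is a fibre bundle outside a finite subset of $Z$. When the structure group is chosen minimal, all obstructions are detected on its abelianization, and only the N\'eron--Severi group matters. This treats surfaces of algebraic dimension zero and quotients of simple tori (Section~\ref{sec:curvefree}).

The remaining cases reduce to torus fibrations. Here we lift translations of the fibres to $\sE$, compatibly with tensor operations (Section~\ref{sec:hom}), and reglue. The outcome lies over a base that has already been treated. This is direct in Section~\ref{sec:twist}. For elliptic threefolds the lifts do not glue, and the obstruction is removed by a weight argument (Section~\ref{sec:ell}). In one last case the fibre and the gluing must move simultaneously, and we write down a Beltrami differential (Section~\ref{sec:mixed}).

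\subsection{Earlier work}

The closest earlier result is Lin's theorem on threefolds~\cite{Lin17}, which is the case $\dim X = 3$ of the statements above. Lin treats $\P^1$-fibrations over surfaces by deforming twisted rank two bundles and by lifting cocycles of translations; special cases go back to Schrack~\cite{Sch12}. Our arguments over surfaces extend his to arbitrary fibres. Twisting by translations goes back to Kodaira and was developed in~\cite{Lin16, CHL19, Lin18}. The idea of making the twist trivial near the algebraic part of the degenerate locus is taken from Lin's work on algebraic codimension one~\cite{Lin18}.

Meromorphic structure groups were studied by Fujiki~\cite{Fuj83}, and our obstruction calculation is modelled on Mukai's trace argument~\cite{Muk84}. From Voisin we borrow the use of the Bando--Siu theorem on non-algebraic tori~\cite{Voi02}, and the idea of encoding an endomorphism of a torus in two line bundles~\cite{Voi06}. Further negative results on uniruled spaces can be found in~\cite{GS20}.

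\section{Notation and standard facts}

\subsection{Complex spaces}

We write $a(Z)$ for the algebraic dimension. \emph{General} means outside a proper analytic subset. A torus is \emph{simple} if it has no nonzero proper subtorus. A simple non-algebraic torus has no proper subvarieties of positive dimension, by Ueno's theorem on subvarieties of tori.

Let $Y \to B$ be a fibration of a compact K\"ahler manifold over a projective base, with abelian varieties as general fibres. The translations of the general fibres are parametrized by a projective variety $J \to B$, which acts meromorphically on $Y$. Indeed, their graphs are dense in a compact component of the cycle space, of Fujiki class $\mathcal C$~\cite{Fuj78}. It has a section and algebraic general fibres over $B$, so it is Moishezon~\cite{Cam81}.

We use Fujiki's classification~\cite{Fuj83} in the following form.

\begin{thm}[{\cite[Prop.~1.11]{Lin17}}] \label{thm:class}
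A non-uniruled compact K\"ahler threefold with $a \le 1$ is bimeromorphic to one of the following, where $G$ is a finite group and $C$ is a smooth projective curve.
\begin{enumerate}
\item $T/G$, with $T$ a torus and $a(T) = 0$.
\item $(S \times C)/G$, with $S$ a surface and $G$ acting diagonally.
\item A fibration over a curve, without multisection, whose general fibre is a two-dimensional torus $F$. If $F$ is not algebraic, this is the quotient by $G$ of a smooth isotrivial fibration $Y \to C$.
\end{enumerate}
\end{thm}

In the last case $Y$ is K\"ahler, being a three-dimensional fibre bundle of class $\mathcal C$ with K\"ahler base and fibre~\cite{Gra18}. The monodromy preserves a K\"ahler class on $F$ and hence is finite. After an \'etale base change, $Y \to C$ is a principal torus bundle.

\subsection{Deformation theory}

The quotient of a locally trivial deformation by a finite group acting fibrewise is locally trivial. The functorial resolution of a locally trivial deformation over a smooth base is a smooth family. Local holomorphic vector fields lift to the functorial resolution. See~\cite{Gra18, BGL22}.

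Let $Y \to B$ be proper, and let $\zeta_1, \dots, \zeta_k$ be \v Cech $1$-cocycles on $B$ with values in a sheaf of commuting vertical vector fields. Regluing by $\exp(\sum t_i \zeta_i)$ gives a deformation of $Y$ which is trivial locally over $B$. We call it the \emph{twist} by the $\zeta_i$.

\emph{Green's criterion}~\cite[Prop.~5.20]{Voi03} reads as follows. Let $H'$ be a subvariation of the second rational cohomology of a K\"ahler family over a smooth germ $\Delta$, and let $w \in H'^{1,1}$ be real. If contraction with $w$ maps $T_0\Delta$ onto $H'^{0,2}$, then there are $t_n \to 0$ and rational classes $w_n \to w$ with $w_n$ of type $(1,1)$ at $t_n$.

\begin{dfn}[Good bases and models]
An irreducible compact space $Z$ is \emph{good} if every compact K\"ahler manifold Moishezon over $Z$ has an algebraic approximation.

Let $X$ be Moishezon over $Z$, and let $Z$ be bimeromorphic to $Y/G$ with $G$ finite. A \emph{model of $X$ over $Y$} consists of a torsion-free $G$-sheaf $\sE$ on $Y$, an invariant irreducible subspace $X' \subset \P(\sE)$ dominating $Y$, and a bimeromorphic \emph{morphism} $X'/G \to X$.
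\end{dfn}

Models exist, since indeterminacies can be resolved by equivariant projective blowups. We always fix a coherent subsheaf $\sI \subset \Sym^m \sE$ which cuts out $X'$ over the general point of $Y$. A linear vector field on $\sE$ that generically preserves $\sI$ is tangent to $X'$.

A space which is Moishezon over a good one is good. In particular Moishezon spaces are good, because a Moishezon K\"ahler manifold is projective.

\begin{lem}[Reduction to a model] \label{lem:red}
Suppose that $X' \to Y$, or its composition with the functorial resolution of $X'$, has an equivariant deformation to Moishezon morphisms $X'_t \to Y_t$ over a smooth germ, the deformation of the source being locally trivial. If $Y_t/G$ is good for arbitrarily small $t$, then $X$ has an algebraic approximation.
\end{lem}

\begin{proof}
Resolving $X'_t/G$ gives a deformation of a smooth modification of $X$. It blows down to a deformation $X_t$ of $X$~\cite[Prop.~11.4]{KM92}. The manifolds $X_t$ are K\"ahler and Moishezon over $Y_t/G$. So arbitrarily small ones have an algebraic approximation, and we conclude by openness of versality.
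\end{proof}

\subsection{Two lemmas}

The first one is a device from~\cite{CHL19}.

\begin{lem} \label{lem:11}
Let $f\colon Y \to B$ be a fibration of compact K\"ahler manifolds of relative dimension $d$. Let $\alpha \in H^2(Y, \Q)$ satisfy $\alpha^{0,2} = f^* b$ and $e := f_*(\alpha^d) \ne 0$. Then $\alpha - f^* f_*(\alpha^{d+1})/((d+1)e)$ is of type $(1,1)$.
\end{lem}

\begin{proof}
We have $f_*(\alpha^{d+1}) = f_*\big((\alpha^{1,1})^{d+1}\big) + (d+1)e\,(b + \bar b)$.
\end{proof}

Let $\Gamma$ be a linear algebraic group. A \emph{meromorphic $\Gamma$-bundle} on an irreducible compact space $Z$ is a reduction $P$ to $\Gamma$ of the linear or projective frame bundle of a coherent sheaf, over a dense Zariski open set, whose closure in the natural projective compactification is analytic. A map on $P$ is called meromorphic if it is so on this closure.

\begin{lem}[Constancy] \label{lem:const}
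Let $\varphi$ be an equivariant meromorphic map from $P$ to a quasi-projective $\Gamma$-variety. For general $z \in Z$, the orbit $\varphi(P_z)$ depends only on the image of $z$ under the algebraic reduction.
\end{lem}

\begin{proof}
The closure of the image of $\varphi$ is algebraic. By Rosenlicht's theorem, its general orbits are separated by finitely many invariant rational functions. Their pullbacks descend to meromorphic functions on $Z$.
\end{proof}

\section{Homogeneous bundles in families} \label{sec:hom}

A vector bundle on a torus is \emph{homogeneous} if it is an iterated extension of line bundles in $\Pic^0$. Equivalently, it is isomorphic to all its translates~\cite{Mat59, Mor59}.

\subsection{Normal forms}

Let $Y \to (U, 0)$ be a smooth family of tori over a smooth germ, and choose a section. Let $M$ be a vector space and $\Theta\colon U \to H^1(Y_0, \C) \otimes \End M$ a holomorphic map with commuting components. We denote by $\sE(\Theta)$ the bundle whose sections are the $M$-valued functions on the universal cover such that
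\[ \phi(z + \gamma) = e^{2\pi i \Theta(\gamma)} \phi(z), \qquad \gamma \in H_1(Y_0, \Z). \]
Differentiation along the fibres defines a flat relative connection on $\sE(\Theta)$. We write $\partial_\gamma$ for the derivative in the direction $\gamma \in H_1(Y_0, \R)$, regarded as a holomorphic vertical vector field. Let $b(u) \in H^{1,0}(Y_u) \otimes \End M$ be holomorphic in $u$, with components commuting with each other and with those of $\Theta$. Multiplication by $e^{2\pi i b(z)}$ identifies $\sE(\Theta)$ with $\sE(\Theta + b)$, and under this identification
\begin{equation} \label{eq:gauge}
\partial_\gamma^{\Theta + b} = \partial_\gamma^{\Theta} + 2\pi i\, b(\gamma).
\end{equation}

A \emph{normal form centred at $0$} is a bundle $\bigoplus_x \sE(x + N_x)$, where the $x \in H^1(Y_0, \R)$ are distinct modulo $H^1(Y_0, \Z)$, and $N_x\colon U \to H^{0,1}(Y_0) \otimes \End M_x$ is nilpotent at $0$.

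\begin{prp} \label{prp:normal}
After shrinking $U$, the following hold.
\begin{enumerate}
\item Every vector bundle on $Y$ which is homogeneous on $Y_0$ has a normal form.
\item A homomorphism $\sE(x + N) \to \sE(x' + N')$ is zero unless $x - x'$ is integral. If $x = x'$, it is given by a holomorphic matrix on $U$ intertwining $N$ and $N'$.
\end{enumerate}
\end{prp}

\begin{proof}
Write a section of $\sE(\Theta)$, $\Theta = x + N$, as $e^{2\pi i \Theta(z)} \psi(z)$, where $\Theta$ is extended $\R$-linearly and $\psi$ is periodic. On $Y_u$ the Fourier coefficients satisfy $(n + x + N(u))^{0,1} \psi_n = 0$ for $n \in H^1(Y_0, \Z)$. The eigenvalues of $N(u)$ are small, while $(n+x)^{0,1}$ is bounded away from zero if $n + x \ne 0$. So only $n = -x$ can occur, and then $N \psi_n = 0$. Applied to $\mathscr H\!om$, this gives~(2).

On $Y_0$, statement (1) is the classical description of homogeneous bundles~\cite{Mat59, Mor59}. Thus the bundle on $Y_0$ is $\bigoplus L_x \otimes M_x$, with $L_x$ unitary flat and with Dolbeault operator modified by a constant form. The group $H_1(Y_0, \R)$ acts on it by unitary parallel transport. The invariant $\End$-valued forms are the constant block diagonal ones, and by Fourier expansion they include all harmonic forms.

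Describe $Y_u$ by an invariant Beltrami differential, and the bundle on $Y_u$ by an $\End$-valued $(0,1)$-form $A(u)$, holomorphic in $u$ and in Kuranishi gauge $\db^* A = 0$. Then $A(u)$ is the only small solution of Kuranishi's equation with its harmonic part. The equation and the harmonic part are invariant, hence so is $A(u)$. Integrability says that the components of the resulting constant form commute. This is a normal form.
\end{proof}

Consequently such a bundle has a \emph{canonical} flat relative connection $\nabla^0$, which depends only on the centre $0$. It is compatible with homomorphisms, tensor products and isogenies. To move the centre to a nearby point $u$, one splits each $M_x$ according to the eigenvalues of $N_x(u)$ and adds a suitable $b$ as in~\eqref{eq:gauge}.

\subsection{Criteria for homogeneity}

\begin{lem} \label{lem:2torus}
Let $\sF$ be a vector bundle with $\ch_2 = 0$ on a non-algebraic two-dimensional torus $F$. If $a(F) = 0$, or if $\sF$ is semistable of degree zero, then $\sF$ is homogeneous.
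\end{lem}

\begin{proof}
Refine the Harder--Narasimhan filtration so that the quotients $Q$ are torsion-free and stable. The intersection form on $\NS(F)$ is negative semidefinite, so Bogomolov's inequality gives $\ch_2(Q) \le c_1(Q)^2/(2 \rk Q) \le 0$. Equality must hold throughout, and either hypothesis then gives $c_1(Q) = 0$. By~\cite{BS94}, $Q$ is locally free and unitary flat. Being stable, it has rank one.
\end{proof}

\begin{lem} \label{lem:ellhom}
Let $p\colon Y \to W$ be an elliptic fibration of compact K\"ahler manifolds which is not Moishezon. Then every coherent sheaf $\sF$ on $Y$ is homogeneous on the general fibre.
\end{lem}

\begin{proof}
All line bundles, hence all coherent sheaves, have degree zero on the fibres. In particular no proper subvariety dominates $W$. If $\sF$ were unstable on the general fibre, the image of $p^* p_* \sF^{\otimes k} \to \sF^{\otimes k}$ would have positive degree for $k \gg 0$. Semistable bundles of degree zero on an elliptic curve are homogeneous.
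\end{proof}

\subsection{Spectral sections} \label{sec:spectral}

Keep the setting of Lemma~\ref{lem:ellhom}, with $\dim Y = 3$. Assume that all fibres of $p$ are Moishezon, and that $W$ is projective or $p$ is a principal bundle. Let $J \to W$ be the Jacobian and let $\sE$ be torsion-free.

The Jordan--H\"older factors of $\sE$ on the fibres form the \emph{spectral cover} in $J$, cf.~\cite{FMW99}. It is described by the condition $H^1(Y_w, \sE(y' - y)) \ne 0$ on $(y, y') \in Y \times_W Y$. Hence its closure is analytic, and homogeneity on the fibre is a Zariski open condition on $W$.

Suppose that the spectral cover is a union of meromorphic sections $s$, the \emph{spectral sections}. Then generically $\sE = \bigoplus \sE_s$, where $\sE_s$ has $s$ as its only spectral section. Each $\sE_s$ extends to a coherent subsheaf of $\sE$. Indeed, on $Y \times_W Y$ the graph of the translation by $s$ minus the diagonal represents $s$. The evaluation map for homomorphisms from this line bundle shows that the fibrewise socle of $\sE_s$ is a meromorphic subbundle, and one proceeds by induction. Taking determinants, we see that a multiple of $s$ is the spectral section of a line bundle on $Y$.

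An irreducible curve $D \subset W$ is called \emph{transcendental} if $p^{-1}(D)$ is not Moishezon.

\begin{lem} \label{lem:A}
The fibre over a general point of a transcendental curve is a multiple of a smooth elliptic curve. If these multiplicities are all one, then there is an analytic subset $A \subset W$, with $p^{-1}(A)$ Moishezon, over whose complement $p$ is smooth and $\sE$ is locally free and homogeneous on every fibre.
\end{lem}

\begin{proof}
A non-Moishezon component $S$ of $p^{-1}(D)$ dominates $D$. It is an elliptic surface of algebraic dimension one, so no curve in $S$ dominates $D$. Thus over a general point of $D$ the surface $S$ is smooth and meets no other component, which gives the first claim. There it also misses the locus where $\sE$ is not locally free, because that locus has dimension at most one. By Lemma~\ref{lem:ellhom} for a resolution of $S$, the sheaf $\sE$ is homogeneous on the general fibre over $D$. So the locus in $W$ where one of the required properties fails contains no transcendental curve.
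\end{proof}

\section{Bases without subvarieties} \label{sec:curvefree}

In this section we prove the following two results.

\begin{prp} \label{prp:surf0}
Every compact K\"ahler surface of algebraic dimension zero is good.
\end{prp}

\begin{prp} \label{prp:simple}
Let $T$ be a simple non-algebraic three-dimensional torus, $G$ a finite group of automorphisms, and $X$ a compact K\"ahler manifold Moishezon over $T/G$. If $T/G$ is not exceptional, or if $\dim X \le 4$, then $X$ has an algebraic approximation.
\end{prp}

\subsection{The minimal structure group}

Let $Z$ be either $T/G$, or the surface obtained from a K3 surface or torus of algebraic dimension zero by contracting all curves. Then $Z$ has isolated quotient singularities and no proper subvarieties of positive dimension.

Let $h\colon X' \to Z$ be a smooth model of $X$, with $\sE = h_* \O(1)$ of rank $N$. Apply Lemma~\ref{lem:const} to the Hilbert scheme of $\P^{N-1}$. It shows that over $Z^\circ = Z \setminus \Sigma$, for a finite set $\Sigma$ containing the singular points,
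\[ X' = P \times^\Gamma F. \]
Here $F \subset \P^{N-1}$ is stable under $\Gamma \subset \mathrm{PGL}_N$, and $P$ is a meromorphic $\Gamma$-bundle. Choose $\Gamma$ minimal. Then:
\begin{equation} \label{eq:min}
\text{Every equivariant meromorphic map from $P$ to a $\Gamma$-variety is constant.}
\end{equation}
Indeed, the map generically takes values in one orbit, and the preimage of a point is a reduction to its stabilizer.

Every representation of $\Gamma$ is a subquotient of a sum of tensor powers of $\End \C^N$. So the associated bundles extend to reflexive sheaves on $Z$, and their holomorphic sections over $Z^\circ$ are meromorphic. Let $\sA$ be the extension of $\ad P$.

Let $\mf Z \to \Delta$ be a locally trivial deformation over a smooth germ, with a fixed trivialization near $\Sigma$. Write $\Delta_n$ for the infinitesimal neighbourhoods of $0$. A \emph{framed deformation} of $P$ over $\Delta_n$ is a deformation to $\mf Z^\circ|_{\Delta_n}$, together with an isomorphism to the constant deformation on a punctured neighbourhood of $\Sigma$, taken as a germ. Framed liftings to $\Delta_{n+1}$ exist and are isomorphic locally on $Z$. Their infinitesimal automorphisms form the sheaf $j_! \ad P$, where $j\colon Z^\circ \to Z$. Since $\sA / j_! \ad P$ is supported on $\Sigma$, the obstruction space is
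\[ H^2(Z, j_! \ad P) = H^2(Z, \sA). \]

\begin{lem} \label{lem:framed}
If these obstructions always vanish, then $X' \to Z$ extends to a projective morphism $\mf X' \to \mf Z$, where $\mf X'$ is a deformation of $X'$ over $\Delta$.
\end{lem}

\begin{proof}
A power of $\O(N) \otimes h^* \det \sE^{-1}$ defines an $h$-ample line bundle $L$, which over $Z^\circ$ is associated with a $\Gamma$-linearized line bundle on $F$. Given compatible framed deformations $P_n$, glue $P_n \times^\Gamma F$ to the constant deformation of $X'$ near $h^{-1}(\Sigma)$, and do the same for $L$. This is a formal deformation of $(X', L, h)$.

Such deformations are parametrized by an analytic germ over $\Delta$, namely the relative Douady space of morphisms from the semiuniversal family of $(X', L)$ to $\mf Z$. This germ has a formal section, hence a convergent one~\cite{Art68}. Finally, relative ampleness is an open condition.
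\end{proof}

\subsection{Proof of Proposition~\ref{prp:surf0}}

\subsubsection*{Step 1: The family}
Let $S \to Z$ be the minimal resolution. The lattice $\NS(S)$ is negative definite, and the locus $\Delta \subset \Def(S)$ where it stays of type $(1,1)$ is smooth. Green's criterion, applied to $\NS(S)^\perp$ and a class of positive square, gives projective fibres arbitrarily close to $0$. Contracting the $(-2)$-curves of $S$ in the family gives a locally trivial deformation $\mf Z \to \Delta$ to which all line bundles on $Z$ extend.

Let $\sigma_t$ be a generator of the relative dualizing sheaf. By Moser's argument on the local uniformizations, we may choose the trivialization near $\Sigma$ so that $\sigma_t$ is independent of $t$ there.

\subsubsection*{Step 2: Reduction to commutative groups}
Put $\mf g = \Lie \Gamma$. By Serre duality and~\eqref{eq:min},
\[ H^2(Z, \sA)^* = H^0\big(Z^\circ, (\ad P)^*\big) = (\mf g^*)^\Gamma. \]
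An invariant linear form on $\mf g$ vanishes on $\Lie [\Gamma, \Gamma]$. So this space is spanned by the differentials of homomorphisms $\chi$ from $\Gamma$ to $\bG_m$ or $\bG_a$. Pairing an obstruction with $d\chi$ gives the obstruction for the induced framed deformation of $Q = \chi_* P$. It remains to see that framed deformations of $Q$ always lift.

The framed deformations of $Q$ over $\Delta_n$ form a torsor under $H^1(Z, j_!\, \mf m\O_{\mf Z_n})$, where $\mf m$ is the maximal ideal of $\Delta$. The transition maps between these groups are surjective, because $H^2(\mf Z_n, \O)$ is free over $\O_{\Delta_n}$. So it suffices to exhibit one framed deformation of $Q$ over each $\Delta_n$.

\subsubsection*{Step 3: The groups $\bG_m$ and $\bG_a$}
For $\bG_m$, replacing $\chi$ by a power multiplies the obstruction by a nonzero integer. We may thus assume that $Q$ extends to a line bundle on $Z$. This extends to $\mf Z$, and it can be framed since it is trivial near $\Sigma$.

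For $\bG_a$, the bundle $Q$ is a class $\eta \in H^1(Z^\circ, \O)$. Consider the exact sequence
\[ 0 \to H^1(\mf Z_n, \O) \to H^1(\mf Z_n^\circ, \O) \to \bigoplus_{z \in \Sigma} (R^1 j_* \O)_z \otimes \O_{\Delta_n} \to H^2(\mf Z_n, \O) \cong \O_{\Delta_n}. \]
The last map sends $\eta \otimes 1$ to the sum of the residues of $\eta \sigma_t$. By Step~1 this sum does not depend on $t$, and it vanishes for $t = 0$. So $\eta \otimes 1$ comes from a class on $\mf Z_n^\circ$. As $H^1(\mf Z_n, \O) \to H^1(Z, \O)$ is surjective, this class can be chosen to restrict to $\eta$. We conclude by Lemmas~\ref{lem:framed} and~\ref{lem:red}. \qed

\subsection{Simple tori of dimension three} \label{sec:tori}

Let $T$ be simple and non-algebraic of dimension three. Put $V = H_1(T, \Q)$ and let $I$ be the complex structure on $V_\R$. The division algebra $K = \End_\Q T$ has dimension dividing six, so it is a field. The linear parts of $G$ generate a cyclotomic subfield $k$. Its degree is not six, since a torus with multiplication by a sextic CM field is algebraic. So $k$ is $\Q$ or imaginary quadratic.

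A nonzero class $\psi \in \NS(T)_\Q$ is nondegenerate and indefinite. We have $\NS(T)_\Q = K_0 \psi$, where $K_0 \subset K$ is the fixed field of the adjunction with respect to $\psi$. The form $\psi$ is the trace of a symplectic form over $K_0$, so $K_0$ is $\Q$ or cubic. If $K_0$ is cubic, it has just one real place. Otherwise $V_\R$ would be an orthogonal sum of three complex lines, and some $a\psi$ would be positive.

A line bundle with class $\psi \ne 0$ has cohomology only in degree one if $\psi^3 < 0$, and only in degree two if $\psi^3 > 0$. Since $(a\psi)^3 = \mathrm N(a) \psi^3$ in the cubic case, we see in all cases:
\begin{equation} \label{eq:cone}
\text{The set } \{ \psi \in \NS(T) \mid \psi^3 < 0 \} \text{ is closed under addition.}
\end{equation}

The quotient $T/G$ is exceptional if $K_0$ is cubic and $k \ne \Q$. Then $K = K_0 k$ has degree six, and $I$ is one of the finitely many square roots of $-1$ in $K \otimes \R$. This leaves countably many pairs $(T, G)$. The adjunction is nontrivial on $k$, so $G$ acts trivially on $\NS(T)$. As $T$ is not algebraic, $k$ acts on $H^{1,0}(T)$ with multiplicities $1$ and $2$. Hence $h^{2,0}(T)^G = 2$.

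\begin{exm}
Let $K_0$ be a cubic field with one real place, $k = \Q(i)$ and $K = K_0 k$. Write $K \otimes \R = K_0 \otimes \C = \C^3$, with the real place first. Let $T = (K \otimes \R)/\O_K$ with $I = (i, -i, -i)$, and $G = \langle i \rangle$. The involution $\iota$ of $K/K_0$ sends $I$ to $-I$. So the alternating forms $\mathrm{Tr}(a i\, x\, \iota(y))$, $a \in K_0$, lie in $\NS(T)_\Q$.

Since $K$ acts irreducibly on $V$, the torus is simple or isogenous to the cube of an elliptic curve. In the second case $I$ would lie in the real span of a quadratic subfield of $K$, which can only be $k$. This is not so. Finally $T$ is not algebraic, because $K$ is not a CM field. Thus $T/G$ is exceptional.
\end{exm}

\begin{lem} \label{lem:toriapprox}
Let $\Lambda \subset \NS(T)$ be a $G$-stable subgroup. If $\rk \Lambda \le 1$ or $T/G$ is not exceptional, then $T$ has an equivariant algebraic approximation over a smooth germ along which $\Lambda$ stays of type $(1,1)$.
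\end{lem}

\begin{proof}
For $\Lambda = 0$, apply Green's criterion to the invariant cohomology and an invariant K\"ahler class, as in~\cite{Gra18}. In general, the complex structures near $I$ which commute with $k$ and preserve $\Lambda$ form a complex manifold. It is an orbit of the group $H$ of $k$-linear automorphisms of $V_\R$ fixing $\Lambda$.

Let $\Lambda = \Z\psi$. Then $\psi$ is $G$-invariant, since $\psi^3 \ne 0$. Diagonalizing with respect to an invariant K\"ahler form gives a $\psi$-orthogonal splitting $V_\R = V_+ \oplus V_-$, stable under $I$ and $k$, into a positive and a negative part. The $H$-orbit of $V_+$ is open in the Grassmannian of $k_\R$-subspaces. So $uV_+$ is rational for some $u \in H$ arbitrarily close to $1$. Then $\psi|_{uV_+} \oplus (-\psi)|_{uV_-}$ polarizes $uIu^{-1}$.

In the remaining case $k = \Q$, the field $K_0$ is cubic, $V = K_0^2$ and $I \in H = \mathrm{SL}_2(\R) \times \mathrm{SL}_2(\C)$. Here $I$ is conjugate to one of $\pm I_0$, where $I_0 \in \mathrm{SL}_2(\Q)$ is the rotation of order four. The conjugates of $\pm I_0$ under the dense subgroup $\mathrm{SL}_2(K_0) \subset H$ give tori isogenous to $(\C/\Z[i])^3$.
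\end{proof}

\subsection{Proof of Proposition~\ref{prp:simple}}

Finite covers of $T/G$ are again quotients of tori isogenous to $T$. So if $\dim X \le 4$, we may pass to the Stein factorization and assume that $F$ is connected.

\subsubsection*{Step 1: The group $\Gamma^0$ is solvable}
Replace $T$ by an \'etale cover, enlarging $G$, so that the pullback of $P$ has a component $P^0$ which is a $\Gamma^0$-bundle. Property~\eqref{eq:min} holds for $P^0$. Indeed, the $G$-translates of an equivariant map $P^0 \dashrightarrow M$ define a map from $P$ to a symmetric power of $\Gamma \times^{\Gamma^0} M$. This is constant, so the original map takes finitely many values.

Let $M$ be an irreducible representation of $\Gamma^0$. By~\eqref{eq:min} for Grassmannians, the associated reflexive sheaf $\sF$ has no subsheaves of intermediate rank. So it is stable for every K\"ahler class, and its discriminant is nonnegative on all K\"ahler classes~\cite{BS94}. In other words, the discriminant is a semipositive rational $(1,1)$-class on the dual torus. That torus is simple and non-algebraic, so the discriminant is zero. By~\cite{BS94} again, $\mathscr E\!nd\, \sF$ is unitary flat, hence a sum of line bundles. By~\eqref{eq:min}, $\End M$ is a sum of characters, and therefore $\dim M = 1$.

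Thus $\Gamma^0 = U \rtimes R$, with $U$ unipotent and $R$ an algebraic torus. On a punctured three-dimensional ball we have $H^1(\O) = H^1(\O^*) = 0$. So $P^0$ extends uniquely to a principal bundle on $T$.

\subsubsection*{Step 2: The weights}
Let $L_\chi$ be the line bundle given by a character $\chi$ of $R$. By~\eqref{eq:min}, it is trivial only for $\chi = 0$. A weight $\chi$ of $U^{\mathrm{ab}}$ gives a non-split two-dimensional representation, hence by~\eqref{eq:min} a nonzero class in $H^1(T, L_\chi)$. So $\chi = 0$ or $c_1(L_\chi)^3 < 0$. By~\eqref{eq:cone}, the same holds for all weights of $\Lie U$, and the nonzero weight spaces span an ideal $\Lie U_+$. The bundle associated with this ideal has $H^2 = 0$.

We have $\Gamma^0/U_+ = R \times U_0$ with $U_0$ unipotent. By~\eqref{eq:min}, $\Hom(U_0, \bG_a)$ injects into $H^1(T, \O)$. If $U_0$ were not commutative, it would have as a quotient a central extension of $U_0^{\mathrm{ab}}$ by $\bG_a$ with nonzero commutator form. The image of this form in $\bigwedge^2 H^1(T, \O) = H^2(T, \O)$ is nonzero. But it is the obstruction to lifting the $U_0^{\mathrm{ab}}$-bundle to the extension, a contradiction. So $\Gamma^0/U_+$ is commutative.

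\subsubsection*{Step 3: Conclusion}
Let $\Lambda$ consist of the classes $c_1(L_\chi)$. If $\dim X \le 4$, then $R$ acts faithfully on a point or an irreducible curve, so $\rk \Lambda \le 1$. Hence Lemma~\ref{lem:toriapprox} applies. Let $\mf Z$ be the quotient by $G$ of the resulting family.

By Step~2, the obstruction space $H^2(T, \ad P^0)^G$ injects into that of the induced $\Gamma^0/U_+$-bundle. This bundle consists of line bundles with classes in $\Lambda$ and of elements of $H^1(T, \O)$. Their deformations along the family are unobstructed. Lemmas~\ref{lem:framed} and~\ref{lem:red} finish the proof. \qed

\section{Twisting torus fibrations} \label{sec:twist}

\begin{prp} \label{prp:ab}
Let $f\colon Z \to C$ be a fibration of a compact K\"ahler manifold over a curve, whose general fibre is an abelian variety. If $a(Z) = 1$, then $Z$ is good.
\end{prp}

\begin{proof}
Let $\sF$ be a coherent sheaf on $Z$. For general $z \in Z_c$, pull $\sF$ back along $J_c \to Z_c$, $g \mapsto g + z$. This is a meromorphic family of sheaves on the projective variety $J$, parametrized by $Z$. Frames of the spaces of sections of a high twist define an equivariant map to a Quot scheme of $J$. By Lemma~\ref{lem:const}, the isomorphism class depends only on $c$. So $\sF$ is homogeneous on the general fibre.

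Take a model over $Z$ and a general $c \in C$. By Proposition~\ref{prp:normal}, the connection $\nabla^c$ on $\sE$ preserves $\sI$. Hence every twist of $Z$ by translation fields on a punctured disc around $c$ lifts to the model.

Let $H' \subset H^2(Z, \Q)$ consist of the classes which are of type $(1,1)$ on $Z_c$. It is a subvariation along any such twist. The sheaf $R^2 f_* \O_Z$ is torsion-free, by~\cite{Tak95} and duality, so $H'^{0,2} = H^1(C, R^1 f_* \O_Z)$. The projection of the polarizable Hodge structure $H^2(Z_c, \Q)$ onto its Hodge classes preserves the image of $H^2(Z, \Q)$. By Kleiman's criterion it sends K\"ahler classes to ample ones. So there is a real class $w \in H'^{1,1}$ which is ample on $Z_c$.

Near $c$, contraction with $w$ identifies translation fields with sections of $R^1 f_* \O_Z$, and cocycles on the punctured disc generate $H^1(C, R^1 f_* \O_Z)$. By Green's criterion, arbitrarily small twists $Z_t$ carry a line bundle which is ample on $Z_c$. These are Moishezon, and Lemma~\ref{lem:red} applies.
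\end{proof}

Together with Proposition~\ref{prp:surf0}, this gives:

\begin{cor} \label{cor:surf}
Every compact K\"ahler surface is good. \qed
\end{cor}

\begin{lem} \label{lem:nomulti}
Let $f\colon Y \to C$ be a K\"ahler principal bundle under a two-dimensional torus $F$, with $a(Y) = 1$ and without multisection. Then no proper subvariety dominates $C$, and every coherent sheaf has $c_1^2 = \ch_2 = 0$ on the general fibre.
\end{lem}

\begin{proof}
For a divisor $D$ dominating $C$, the sheaf $f_* \O(2D)$ would have rank at least two, giving $a(Y) \ge 2$. If a rational $(2,2)$-class $\gamma$ had degree one on the fibres, then $\beta \mapsto f_*(\beta\gamma)$ would split the inclusion of Hodge structures $H^1(C) \subset H^1(Y)$. The complement defines a map from $Y$ to a torus which is an isogeny on $F$. Its fibres are multisections.
\end{proof}

\begin{prp} \label{prp:principal}
Let $Y \to B$ be a K\"ahler principal bundle under a torus $F$, on which a finite group $G$ acts compatibly with the projection. Then $Y/G$ is good in the following cases.
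\begin{enumerate}
\item $Y$ is a three-dimensional torus with $a(Y) = 0$, and $F$ is an elliptic curve.
\item $Y \to B$ is as in Lemma~\ref{lem:nomulti}, and $a(F) = 0$.
\end{enumerate}
\end{prp}

\begin{proof}
We first show that all twists by $H^1(B, \O) \otimes \Lie F$ lift to a given model over $Y$. In case (1), the set $A$ of Lemma~\ref{lem:A} is finite, and the spectral sections are constant because $a(B) = 0$. So a normal form remains one at nearby centres. The canonical connections therefore glue over $B \setminus A$, and they preserve $\sI$. Every class in $H^1(B, \O)$ has a cocycle vanishing near $A$. In case (2), $\sE$ and $\sI$ are homogeneous on the general fibre by Lemmas~\ref{lem:nomulti} and~\ref{lem:2torus}. We use cocycles on punctured discs around a general orbit. In both cases, invariant classes give equivariant twists by averaging.

As $Y$ is K\"ahler, the bundle is given by a class $\eta \in H^1(B, \O) \otimes \Lie F$, modulo the image of $H^1(B, H_1(F, \Z))$. This image spans over $\R$, and $\eta$ is invariant modulo it. Hence for a dense set of invariant classes $t$, the bundle with class $\eta + t$ is torsion. Then $Y_t$ is a finite cover of $B \times F$.

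In case (1), $Y_t/G$ is now Moishezon over $B/G$. In case (2), all maps $B \to F$ are constant. So $G$ acts on the factor $F$, and $Y_t/G$ is Moishezon over $F/G$. Apply Corollary~\ref{cor:surf} and Lemma~\ref{lem:red}.
\end{proof}

\section{Elliptic threefolds} \label{sec:ell}

\begin{prp} \label{prp:ell}
Every compact K\"ahler threefold $Z$ with $a(Z) = 2$ is good.
\end{prp}

\subsection{Proof of Proposition~\ref{prp:ell}}

\subsubsection*{Step 0: Setup of notation}
The algebraic reduction is an elliptic fibration over a smooth projective surface. After flattening and resolving, we may assume that all its fibres are Moishezon. Fix a model over $Z$. Make a Galois base change which splits the spectral cover and removes the multiplicities over transcendental curves, and resolve equivariantly. Curves contracted by the base change are not transcendental. We obtain $p\colon Y \to B$, a finite group $G$, and a model $X' \subset \P(\sE)$ over $Y$ to which Lemma~\ref{lem:A} applies.

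Put $B' = B \setminus A$ and $Y' = p^{-1}(B')$. The spectral sections are regular on $B'$. Adding finitely many points to $A$, we arrange that $A$ is nonempty and invariant, and that the locus in $B'$ where two spectral sections meet is a disjoint union of smooth irreducible curves $D_i$.

\subsubsection*{Step 1: A sheaf of vector fields}
Let $\Lambda$ be the group generated by the spectral sections, and $\Lambda_i$ the subgroup generated by their differences that vanish on $D_i$. The local logarithms of the elements of $\Lambda$ form a local system $\wt\Lambda \subset R^1 p_* \O$ on $B'$, which is an extension of $\Lambda$ by $R^1 p_* \Z$. Let $\bV$ be the local system $H_1(Y_b, \Q)$. Dualizing gives an exact sequence
\begin{equation} \label{eq:K}
0 \to \Hom(\Lambda, \Q) \to \bK := \mathscr H\!om(\wt\Lambda, \Q) \to \bV \to 0.
\end{equation}
Taking the logarithms that vanish on $D_i$ embeds $\Lambda_i$ into $\wt\Lambda|_{D_i}$. Define $\mf k$ by
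\begin{equation} \label{eq:k}
0 \to \mf k \to \bK \to \textstyle\bigoplus_i \Hom(\Lambda_i, \Q)_{D_i} \to 0.
\end{equation}

Let $\kappa \in \mf k_b$ have image $\gamma \in \bV_b$. Consider a summand $\sE(\Theta)$ of the normal form of $\sE$ at $b$. The eigenvalues $\lambda$ of $\Theta^{0,1}$ are logarithms of spectral sections, and they agree at $b$. By the definition of $\mf k$, the number $\kappa(\lambda)$ is the same for all of them. Put
\[ v_\kappa := \partial_\gamma - 2\pi i \big( \Theta(\gamma) - \kappa(\lambda) \big). \]
This operator is unchanged if an integral class is added to $\Theta$. By~\eqref{eq:gauge}, it is also unchanged if a $(1,0)$-form is added. So it does not depend on the normal form or on its centre. The $v_\kappa$ commute with each other.

The formula is additive in $(\Theta, \lambda)$. Hence at a general point it also describes the induced operator on $\Sym^m \sE$, which preserves $\sI$ by Proposition~\ref{prp:normal}. Thus $\mf k$ is a sheaf of commuting holomorphic vector fields on $X'$ over $B'$. Invariant classes in $H^1_c(B', \mf k)$ define equivariant twists of the model, trivial near $A$.

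\subsubsection*{Step 2: The directions of twisting}
Put $H = H^2(Y, \Q)$ and $H_0 = p^* H^2(B, \Q)$. Let $H_1 \subset H$ consist of the classes of degree zero on the fibres. Let $N \subset H$ be the intersection of the kernels of all morphisms from $H$ to polarizable Hodge structures. Then $N \subset H_1$, and $H/N$ is polarizable, hence semisimple. So there is an invariant class $\alpha \in H$ of degree one with
\[ \alpha^{0,2} \in (N^G)^{0,2}. \]
Identify $\bV$ with $R^1 p_* \Q$ by Poincar\'e duality. The Leray spectral sequence gives a map $H_1 \to H^1(B', \bV)$.

\begin{clm} \label{clm:lift}
For every $\xi \in N$ there is $\zeta \in H^1_c(B', \mf k)$ with the same image in $H^1(B', \bV)$.
\end{clm}

\begin{proof}
The class $\xi$ vanishes on a resolution of $p^{-1}(A)$, whose cohomology is polarizable. By mixed Hodge theory it vanishes on $p^{-1}(A)$ itself; see~\cite[Prop.~8.2.7]{Del74}, and~\cite{Fuj80} for the K\"ahler case. So $\xi$ lifts to $\wt\xi \in H^2_c(Y', \Q)$. Let $\xi_c \in H^1_c(B', \bV)$ be the Leray component of $\wt\xi$.

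The local system $\wt\Lambda$ is the Hodge realization of the algebraic $1$-motive $[\Lambda \to J]$ over $B'$. So~\eqref{eq:K} is a sequence of admissible variations of mixed Hodge structure, with $\bV$ of weight $-1$ and $\Hom(\Lambda, \Q)$ of weight $-2$. The maps $\bK|_{D_i} \to \Hom(\Lambda_i, \Q)$ are morphisms of variations. By~\cite{Sai90}, the induced maps in cohomology are morphisms of mixed Hodge structures.

Let $\delta$ be the connecting map of~\eqref{eq:K}. If $s \in \Lambda$ is the spectral section of a line bundle $L$, the extension class of $\wt\Lambda$ at $s$ is the Leray component of $c_1(L)$. Hence
\[ \delta(\xi_c)(s) = \pm\, p_*\big(\wt\xi \cup c_1(L)\big) \in H^2_c(B', \Q). \]
The image of this class in $H^2(B, \Q)$ is $\pm p_*(\xi \cup c_1(L))$, which is zero by the definition of $N$. Such sections $s$ span $\Lambda_\Q$, and the top weight quotient of $H^2_c(B', \Q)$ injects into $H^2(B, \Q)$. Since $\Gr^W_0$ is exact, the class of $\xi_c$ in $\Gr^W_0 H^1_c(B', \bV)$ lifts to $\Gr^W_0 H^1_c(B', \bK)$.

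The groups $H^1_c(D_i, \Hom(\Lambda_i, \Q))$ have negative weights. By strictness and~\eqref{eq:k}, the lift is represented by some $\zeta \in H^1_c(B', \mf k)$. The image of $\zeta$ in $H^1_c(B', \bV)$ differs from $\xi_c$ by a class of negative weight. Such a class dies in $H^1(B', \bV)$, whose weights are nonnegative.
\end{proof}

\subsubsection*{Step 3: The periods}
Choose a basis $\xi_i$ of $N^G$ and, by averaging, invariant classes $\zeta_i$ as in Claim~\ref{clm:lift}. Let $Y_t$ be the twist by the $\zeta_i$. At every $t$, the Kodaira--Spencer classes are the images of the $\zeta_i$.

The contraction of a vertical field with a holomorphic $2$-form is pulled back from the base. Its contraction with a $(1,1)$-class $\beta$ is a section of $R^1 p_* \O$ which depends only on $\deg \beta$. So the Hodge structure on $H_1/H_0$ is independent of $t$. This identifies the spaces $(H/H_0)^{0,2}_t = (H_1/H_0)^{0,2}_t$ with each other.

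For $\deg \beta = 1$, contraction with $\beta$ is, up to a constant $c \ne 0$, the natural map $\bV = R^1 p_* \Q \to R^1 p_* \O$. Since $Y$ is K\"ahler, the image of $\zeta_i$ in $H^1_c(B', \bV)$ lifts to $H^2_c(Y', \Q)$. Let $\xi_i' \in H_1$ be the resulting class. Then $\zeta_i \ctr \beta \equiv c\, \xi_i'^{\,0,2}$ modulo $H_0$. On $Y'$, the difference $\epsilon = \xi_i' - \xi_i$ is pulled back from $B'$. So $\epsilon - p^* p_*(\alpha\epsilon)$ vanishes on $Y'$ and is a combination of divisors in $p^{-1}(A)$. Therefore $\zeta_i \ctr \beta \equiv c\, \xi_i^{0,2}$. Integrating, we find
\[ \alpha^{0,2}_t = \alpha^{0,2}_0 \pm c \sum t_i\, \xi_i^{0,2} \quad \text{in } (H_1/H_0)^{0,2}. \]

The $(0,2)$-parts of the rational classes in $N^G$ are dense in $(N^G)^{0,2}$. So for a dense set of $t$ there is $\xi \in N^G$ with $(\alpha - \xi)^{0,2}_t \in H_0^{0,2}$. By Lemma~\ref{lem:11}, $Y_t$ then has a line bundle of positive degree on the fibres, so it is Moishezon. We conclude by Lemma~\ref{lem:red}. \qed

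\section{Bundles of tori of algebraic dimension one} \label{sec:mixed}

\begin{prp} \label{prp:mixed}
Let $Y/G$ be as in Theorem~\ref{thm:class}(3), with $Y \to C$ a principal $F$-bundle and $a(F) = 1$. Then $Y/G$ is good.
\end{prp}

In this case sheaves on $Y$ need not be homogeneous on the fibres $F$, and the canonical lifts of the translations along the elliptic curve in $F$ need not glue. We will make the two defects cancel.

\subsection{Proof of Proposition~\ref{prp:mixed}}

\subsubsection*{Step 0: Setup of notation}
Let $E \subset F$ be the unique one-dimensional subtorus, and let $p\colon Y \to W := Y/E$. The only curves on $W$ are the fibres of $W \to C$, and they are transcendental. So for a model over $Y$, the set $A \subset W$ of Lemma~\ref{lem:A} is finite. Since $a(W) = 1$, the spectral cover is pulled back from $C$. After a Galois base change it consists of maps $s\colon C \to \Pic^0(E)$. Let $\Lambda$ be the group they generate.

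Choose eigenvectors $\partial_z \in \Lie E$ and $\partial_{z'}$ for the action of $G$ on $\Lie F$. Let $dz'$ be a holomorphic eigenform on $W$ with $dz'(\partial_{z'}) = 1$. A finite order automorphism of a non-algebraic two-dimensional torus preserves the holomorphic $2$-form. Hence $\partial_z \otimes \partial_{z'}$ and $d\bar z' \otimes \partial_z$ are $G$-invariant.

\subsubsection*{Step 1: Slopes and spectral sections}
A sheaf whose only spectral section is $0$ is generically an iterated extension of pullbacks from $W$. By Lemma~\ref{lem:ellhom} for $W \to C$, it is homogeneous on the general fibre $Y_c$.

Let $\sF$ have a single spectral section $s$. By Lemma~\ref{lem:nomulti}, we have $c_1(\sF)|_F = \rk \sF \cdot e(s) [E]$ for some $e(s) \in \Q$. Apply the previous paragraph to $\mathscr H\!om(\sF, \sF')$, where $\sF'$ has the same spectral section. It shows that $e(s)$ depends only on $s$, and that $\sF$ is semistable on the general $Y_c$. Thus $e\colon \Lambda \to \Q$ is a homomorphism.

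If $e(s) = 0$, a multiple of $s$ comes from a line bundle which is numerically trivial on $F$, and so lifts to a map $C \to \Pic^0(F)$. All curves in $\Pic^0(F)$ are contracted in $\Pic^0(E)$, so $s$ is constant. Consequently there is a single holomorphic $1$-form $\sigma$ on $C$, possibly zero, such that
\begin{equation} \label{eq:ds}
ds = e(s)\, \sigma \qquad \text{for all } s \in \Lambda.
\end{equation}

\subsubsection*{Step 2: Vector fields}
Let $C^\circ \subset C$ be a small enough invariant dense Zariski open set. Over $C^\circ$, let $\vartheta$ be the linear vector field acting on $\sE_s$ by the scalar $e(s)$. It preserves $\sI$.

For $w \in W \setminus A$, let $v_w$ be the lift of $\partial_z$ by the canonical connection $\nabla^w$ for $p$. The spectral sections are constant on the fibres of $W \to C$. So for each $c \in C$, the $v_w$ with $w$ over $c$ glue to a holomorphic field $v_c$, defined near $Y_c$ outside $p^{-1}(A)$. Moving the centre from $c$ to $c'$ adds to $\Theta$, on $\sE_s$, the $(1,0)$-form conjugate to $s(c') - s(c) \in H^{0,1}(E)$. Let $v$ be the field over $C^\circ$ which equals $v_c$ on $Y_c$ for each $c$. By~\eqref{eq:gauge} and~\eqref{eq:ds}, after rescaling $\sigma$, we have near any $c \in C$
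\begin{equation} \label{eq:v}
v = v_c + \bar\varphi_c\, \vartheta, \qquad d\varphi_c = \sigma, \quad \varphi_c(c) = 0.
\end{equation}
In particular every $v_c$ is tangent to $X'$.

Next fix $c \in C^\circ$ and trivialize $Y$ near $Y_c$. Pull back by multiplication by an integer $n$ with $n^2 e(\Lambda) \subset \Z$. By Lemma~\ref{lem:2torus}, $\sE_s$ becomes the tensor product of $\O(E)^{n^2 e(s)}$ and a bundle which is homogeneous on $Y_c$. Give the first factor its Chern connection with invariant curvature, and the second one its canonical connection. The result is unchanged if $\O(E)$ is twisted by a unitary flat bundle, so it descends. It preserves $\sI$, by the same construction for the summands of $\sI$.

This relative connection lifts $\partial_z$ to $v_c$. Its curvature is a nonzero constant times $dz' \wedge d\bar z' \otimes \vartheta$. Patch the lifts of $\partial_{z'}$ by an invariant partition of unity on $C^\circ$. After rescaling $\vartheta$ and $\sigma$, we obtain a smooth field $v'$ over $C^\circ$ with
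\begin{equation} \label{eq:v'}
\db v' \equiv d\bar z' \otimes \vartheta \pmod{d\bar c}, \qquad [v, v'] = [\vartheta, v'] = 0.
\end{equation}

\subsubsection*{Step 3: The Beltrami differential}
For $c \notin C^\circ$, choose cutoff functions $\chi_c$ on $C$, equivariantly and equal to one near $c$. Put
\[ \wt v = v - \sum \chi_c \bar\varphi_c\, \vartheta, \qquad \nu = \bar\sigma - \db \sum \chi_c \bar\varphi_c. \]
By~\eqref{eq:v}, the field $\wt v$ is smooth outside $p^{-1}(A)$, we have $\db \wt v = \nu \otimes \vartheta$, and $\nu$ vanishes near $C \setminus C^\circ$. Modify $d\bar z'$ equivariantly by a $\db$-exact form on $W$, to get a form $\beta$ which vanishes near $A$ and equals $d\bar z'$ over the support of $\nu$. Then
\[ \mu := \beta \otimes \wt v + \nu \otimes v' \]
is smooth everywhere and $G$-invariant. By~\eqref{eq:v'},
\[ \db\mu = -(\beta \wedge \nu + \nu \wedge d\bar z') \otimes \vartheta = 0. \]
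Also $[\mu, \mu] = 0$. Indeed, $\wt v$ and $v'$ commute, $\nu$ comes from $C$, the form $\beta$ comes from $W$, and $\beta$ is closed over the support of $\nu$.

Locally $\mu$ is a combination of holomorphic vector fields tangent to $X'$, so it lifts to the functorial resolution. Hence $t\mu$ defines compatible equivariant deformations of $Y$, of $\sE$, and of this resolution, all over $C$.

The fibre $F_t$ of $Y_t \to C$ is given by $t\, d\bar z' \otimes \partial_z$. This moves the extension class of $F$ in $H^1(F/E, \O) \otimes \Lie E \cong \C$ linearly, so $F_t$ is an abelian surface for a dense set of $t$. For these $t$, the space $Y_t/G$ is Moishezon or is covered by Proposition~\ref{prp:ab} or~\ref{prp:ell}. Apply Lemma~\ref{lem:red}. \qed

\section{Proof of main results}

\subsection{An auxiliary result}

\begin{lem} \label{lem:mrc}
A compact K\"ahler manifold is Moishezon over its rational quotient.
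\end{lem}

\begin{proof}
We may assume that the quotient map $X \to Z$ is a morphism of K\"ahler manifolds. All holomorphic $2$-forms on $X$ come from $Z$. Lemma~\ref{lem:11}, applied to a rational class close to a K\"ahler class, gives a line bundle which is ample on the general fibre.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection*{\eqref{main3} implies~\eqref{main1}}
Moishezon spaces and surfaces are good (Corollary~\ref{cor:surf}). So are uniruled threefolds, by Lemma~\ref{lem:mrc}, and threefolds with $a = 2$, by Proposition~\ref{prp:ell}. It remains to go through Theorem~\ref{thm:class}.

In case (1), if $T$ is simple we use Proposition~\ref{prp:simple}. Otherwise, since $a(T) = 0$, the torus has exactly one nonzero proper subtorus, which is an elliptic curve. Then Proposition~\ref{prp:principal}(1) applies. In case (2), the threefold is Moishezon over the surface $S/G$. In case (3), we apply Proposition~\ref{prp:ab}, \ref{prp:mixed} or~\ref{prp:principal}(2), according as $a(F) = 2$, $1$ or $0$.

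\subsubsection*{\eqref{main1} implies~\eqref{main2}}
Let $\sE$ be a vector bundle. We may assume $\rk \sE \ge 2$, since a line bundle $L$ is the determinant of $L \oplus \O$. Let $X$ be the blowup of the projective completion of $\sE$ along the zero section. The exceptional divisor $D$ is a projective bundle over $Z$, and the direct image of its conormal bundle is $\sE^*$.

The normal bundle of $D$ has no cohomology. By Kodaira's stability theorems~\cite{Kod63}, any small deformation of $X$ contains a deformation $D_t$ of $D$, which is a projective bundle over a deformation $Z_t$ of $Z$. The direct images of the conormal bundles deform $\sE^*$. If $X_t$ is projective, then so is $Z_t$.

\subsubsection*{\eqref{main2} implies~\eqref{main3}}
Let $Z$ be exceptional. The map $Z \dashrightarrow T/G$ is holomorphic, because $T/G$ contains no curves. Since $G$ acts trivially on $\NS(T)$, there are line bundles on $T/G$ whose classes $\psi_1, \psi_2$ on $T$ are linearly independent. Let $\sE$ be the pullback to $Z$ of their direct sum.

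A deformation of $Z$ blows down to one of $T/G$~\cite[Prop.~11.4]{KM92}. This is locally trivial, as isolated three-dimensional quotient singularities are rigid~\cite{Sch71}. So it comes from an equivariant deformation $T_t$.

If $\sE$ extends, then $\psi_1 + \psi_2$ and $\psi_1 \psi_2$ are Hodge classes on $T_t$. Hence so is $\psi^2$, where $\psi = \psi_1 - \psi_2$. Multiplication by the symplectic form $\psi$ is injective on $H^2$. Applying the infinitesimal generator of the Hodge circle action to $\psi^2$, we conclude that $\psi$ is a Hodge class. So $\psi_1$ and $\psi_2$ are Hodge classes too, and $\End_\Q T_t$ contains $k$ and $\psi_1^{-1}\psi_2$. These generate $K$. By Section~\ref{sec:tori}, this leaves only finitely many complex structures. Thus $T_t \cong T$ for small $t$, and $Z_t$ is not projective. \qed

\subsection{Proof of Theorem~\ref{thm:exc}}

The first statement is contained in Proposition~\ref{prp:simple}. For the second one, take the rank two bundle $\sE$ just constructed. The associated blowup $X$ is a fivefold, and an algebraic approximation of $X$ would give one of $(Z, \sE)$. \qed

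\subsection{Proof of Corollary~\ref{cor:dense}}

The first statement follows from Lemma~\ref{lem:mrc} and Theorem~\ref{thm:main}. We have $h^{2,0}(X) = h^{2,0}(Z)$, and this equals two if $Z$ is exceptional. So by Theorems~\ref{thm:main} and~\ref{thm:exc}, $X$ has an algebraic approximation in each of the three cases.

A general fibre of the rational quotient has trivial normal bundle and $H^1(\O) = 0$. It therefore deforms with $X$ to a family of rationally connected submanifolds covering an open set. Hence the dimension of the rational quotient does not increase under small deformations, and the three hypotheses are open. Thus every fibre over a small representative of $\Def(X)$ has an algebraic approximation. By openness of versality, the projective fibres are dense. \qed

\end{document}
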